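\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}
\title{Spin polynomials classify rational knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the quantum invariants of knots colored by the spin representations of $\mathfrak{so}_{2m+1}$. Skew Howe duality gives a recursion in the rank, which we solve exactly at roots of unity. The solution shows that these invariants determine the Reidemeister torsions of the double branched cover of every knot and, for alternating knots, the differences of its Heegaard Floer correction terms. It follows that finite type invariants distinguish all rational knots, and that they distinguish alternating knots of prime determinant up to mutation.
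\end{abstract}
\maketitle

\section{Introduction and statement of results}

Every irreducible representation of a simple Lie algebra gives rise to a knot polynomial \cite{RT}, and the Taylor coefficients of these polynomials are finite type invariants \cite{BL}. Much is known about computing and categorifying them, and comparatively little about which knots they tell apart.

The difficulty is already visible for rational (two-bridge) knots. Arbitrarily large families of them share their HOMFLY polynomial and signature \cite{Kan}, and hence their uncolored $\mathfrak{sl}_N$ homology for large $N$ \cite{Ras}. It is therefore natural to turn to higher colors. Wedrich \cite{Wed} used skew Howe duality to describe the colored $\mathfrak{sl}_N$ complexes of rational tangles. He showed that their generators are tuples of uncolored generators, recovered the link Floer homology of rational links from them, and asked what can be said about large colors for general links. Closed formulas and geometric models followed \cite{SW}, \cite{Hig}. These results compute invariants from a knot. We go in the opposite direction, with two problems in view.

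\begin{conj}\label{conjV}
`Finite type invariants know the knot.'\\
Two knots with the same finite type invariants are isotopic.
\end{conj}

This is Vassiliev's conjecture, see \cite[Conjecture 1.2]{BNS}.

\begin{ques}\label{quesD}
Do the quantum invariants of a knot $K$ determine the Reidemeister torsion, or the Heegaard Floer homology, of its double branched cover $\Sigma(K)$?
\end{ques}

The two problems are linked. The torsion of $\Sigma(K)$ is the classical tool for classifying rational knots, and its Floer homology classifies alternating knots up to mutation \cite{Gr}.

Let $J_m(K)\in\Z[v^{\pm1}]$ be the \emph{spin polynomial}, that is, the invariant of $K$ colored by the spin representation of $\mathfrak{so}_{2m+1}$, normalized to be $1$ on the unknot. We construct it in section \ref{howe}. Its Taylor coefficients at $v=\sqrt{-1}$ are finite type invariants, and $J_1$ is the Jones polynomial in the variable $-v^2$. Our first result settles Conjecture \ref{conjV} within the class of rational knots.

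\begin{thm}\label{thmA}
Two rational knots are isotopic if and only if they have the same spin polynomials $J_m$ for all $m$. In particular, finite type invariants distinguish rational knots.
\end{thm}

It follows from a statement about all knots. The group $H=H_1(\Sigma(K))$ has odd order $p=\det K$ and carries the linking form $\lk$. Each character of $H$ has the form $\psi=\exp(2\pi i\lk(z,\cdot))$ for a unique $z\in H$, and we put $\ell(\psi)=\lk(z,z)\in\Q/\Z$. For $\psi\ne1$ let $|\tau(\psi)|$ be the absolute value of the Reidemeister torsion of $\Sigma(K)$ twisted by $\psi$, taken to be $0$ if the twisted complex is not acyclic \cite{Tu}. Our convention is that a lens space with core circles $g,g'$ has $|\tau(\psi)|^{-1}=|\psi(g)-1||\psi(g')-1|$.

\begin{thm}\label{thmB}
For every knot $K$, the spin polynomials determine the multiset of pairs $(\ell(\psi),|\tau(\psi)|)$, where $\psi$ runs through the non-trivial characters of $H_1(\Sigma(K))$.
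\end{thm}

The proof compares spin polynomials of different ranks at the same root of unity. This comparison also produces a sequence of knot polynomials with fractional exponents.

\begin{prop}\label{propTheta}
For every knot $K$ and every integer $\beta\ge0$ there is a unique polynomial $\Theta_\beta(K)\in\Z[v^{\pm1/p}]$ with the following property. If $M=2m+1\ge3$ is prime to $p$ and $\zeta=e^{2\pi i/M}$, then $J_m(K)(\zeta)\neq0$ and
\[J_{m+\beta}(K)(\zeta)=\Theta_\beta(K)(\zeta)\cdot J_m(K)(\zeta),\]
where fractional exponents of $\zeta$ are read modulo $M$.
\end{prop}

For alternating knots the first of these polynomials is a Floer theoretic invariant. We write $d$ for the Heegaard Floer correction terms and $\doteq$ for equality up to a sign and a power of $v$. We use the orientation convention in which the cover of the closure of $\sigma_1^3$ has correction terms $\frac12,-\frac16,-\frac16$.

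\begin{thm}\label{thmC}
If $K$ is alternating, then
\[\Theta_1(K)\doteq\sum_{\mathfrak s\in\mathrm{Spin}^c(\Sigma(K))}v^{-4d(\Sigma(K),\mathfrak s)}.\]
\end{thm}

\begin{exa}
The closure of $\sigma_1^3$ has $\Theta_1=-1-2v^{8/3}$. The figure eight knot has $\Theta_1=1+2v^{8/5}+2v^{-8/5}$, and the correction terms of $L(5,2)$ are $0,\pm\frac25,\pm\frac25$.
\end{exa}

\begin{cor}\label{corMut}
Two alternating knots of prime determinant with the same spin polynomials are related by a sequence of Conway mutations.
\end{cor}

The closest earlier work is the following. Rowell and Wenzl \cite{RW} proved that at $v=\zeta$ the braid representations behind $J_m$ are the Gaussian representations of Goldschmidt and Jones \cite{GJ}. The resulting knot invariants see the linking form of $\Sigma(K)$, which does not classify lens spaces. Their theorem is our starting point, and the new information comes from the ranks $m+\beta$. Garoufalidis and Kricker \cite{GaK} obtained the LMO invariant of branched covers from the rational form of the Kontsevich integral, but the LMO invariant does not classify lens spaces either \cite{BNL}. Yamaguchi \cite{Ya} expressed the torsion of $\Sigma(K)$ through twisted Alexander polynomials. A state model for the Links--Gould invariant of alternating knots that involves $\mathrm{Spin}^c(\Sigma(K))$ appears in \cite{CHKT}.

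\subsection*{Structure of this paper}
In section \ref{howe} we construct $J_m$ by a recursion in $m$. Section \ref{roots} solves the recursion at roots of unity and proves Proposition \ref{propTheta}. Section \ref{tors} contains the main asymptotic formula and the proofs of Theorems \ref{thmA} and \ref{thmB}. Section \ref{alt} proves Theorem \ref{thmC} and Corollary \ref{corMut}, and compares our results with colored $\mathfrak{sl}_N$ homology.

\section{Spin polynomials via skew Howe duality}\label{howe}

We write
\[q=v^2,\qquad \delta=q-q^{-1},\qquad [s]=\frac{q^s-q^{-s}}{\delta},\qquad x_k=v^{2k+1}+v^{-2k-1}.\]
Note that $x_{-1}=x_0$. For a polynomial $g$ we abbreviate $g[u]=g(u+u^{-1})$.

\subsection{The Howe dual algebra}
In this subsection the ground field is either $\Q(v)$, or $\C$ with $v$ a primitive root of unity of order $2m+1\ge3$. In both cases $x_0,\dots,x_m$ are distinct, the numbers $[1],\dots,[m+1]$ are non-zero, and $v^{k(k+1)}$ depends only on $x_k$.

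\begin{defi}
Elements $b_1,\dots,b_{n-1}$ of an algebra are \emph{admissible} if $b_ib_j=b_jb_i$ for $|i-j|>1$ and
\begin{equation}\label{serre}
b_i^2b_j-(q+q^{-1})b_ib_jb_i+b_jb_i^2=-\delta^2b_j\qquad\text{for }|i-j|=1.
\end{equation}
They have \emph{rank $m$} if $\prod_{k=0}^m(b_i-x_k)=0$ for all $i$. Let $\A_n$ be the universal algebra generated by admissible elements of rank $m$. In it we put $R_i=f(b_i)$, where $f$ is a polynomial with $f(x_k)=v^{k(k+1)}$ for $0\le k\le m$.
\end{defi}

Up to rescaling, these are the relations of the algebra $U_q'(\mathfrak{so}_n)$ of \cite{GK}.

\begin{lem}\label{braid}
We have $R_{i+1}R_ib_{i+1}=b_iR_{i+1}R_i$, and the $R_i$ satisfy the braid relations.
\end{lem}
\begin{proof}
Take $i=1$. By \eqref{serre}, $b_2$ maps the $x_k$-eigenspace of $b_1$ into the sum of the eigenspaces for $x_{k\pm1}$. With $u=v^{2k+1}$ we have
\begin{equation}\label{ratio}
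\frac{v^{(k\pm1)(k\pm1+1)}}{v^{k(k+1)}}=vu^{\pm1}=\frac{vx_{k\pm1}-v^{-1}x_k}{\delta}.
\end{equation}
Hence $R_1b_2R_1^{-1}$ equals $c:=(vb_1b_2-v^{-1}b_2b_1)/\delta$. Reversing words and exchanging the two indices gives $R_2^{-1}b_1R_2=c$. So $R_2R_1$ conjugates $b_2$ to $b_1$, and therefore $R_2$ to $R_1$.
\end{proof}

A \emph{Markov trace} is a sequence of traces $t_n$ on $\A_n$ with $t_1(1)=1$ and $t_{n+1}(Xb_n^k)=t_n(X)t_2(b_1^k)$ for $X\in\A_n$.

\begin{lem}\label{span}
We have $\A_{n+1}=\sum_k\A_nb_n^k\A_n$. Hence a Markov trace is determined by $t_2$.
\end{lem}
\begin{proof}
First let $n=2$. Write $a=b_1$, $b=b_2$, and let $c$ be as above. Then
\[ab=q^{-1}ba+v^{-1}\delta c,\qquad ac=qca-v\delta b,\qquad cb=qbc-v\delta a.\]
Let $F_d$ be the span of the words in $a,b,c$ with at most $d$ letters from $\{b,c\}$. Modulo $F_{d-1}$ it is spanned by the elements $a^jz_s$, where $z_s=b^sc^{d-s}$. Commuting $a$ through $z_s$ gives
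\[az_s-q^{d-2s}z_sa\equiv v^{-1}\delta[s]\,z_{s-1}+\mathrm{const}\cdot z_{s+1}\pmod{F_{d-1}},\]
with the last term absent for $s=d$. For $d\le m+1$, descending induction on $s$ shows that $F_d$ is spanned by $F_{d-1}$ and the elements $a^ib^da^j$. Since $b^{m+1}\in F_m$, we get $F_{m+1}=F_m$, so $F_m=\A_3$. This is the claim for $n=2$.

For larger $n$ it suffices to show that $b_n\A_nb_n^k$ lies in the stated sum. By induction it is spanned by $\A_{n-1}(b_nb_{n-1}^lb_n^k)\A_{n-1}$, and the three-strand case applies to the middle factor.
\end{proof}

\subsection{Raising the rank}
Let $W$ have the basis $|0\rangle,|1\rangle$, which we call \emph{empty} and \emph{occupied}. Given an element $b$ of an algebra, we define two operators $b'$ and $r(b)$ on $W\otimes W$ with coefficients in that algebra. On $|00\rangle$ and $|11\rangle$ they act by $b$ and $1$ respectively. On the span of $|10\rangle,|01\rangle$ they are
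\[b'=\begin{pmatrix}qb&\delta\\-\delta&q^{-1}b\end{pmatrix},\qquad r(b)=v\begin{pmatrix}b&1\\-1&0\end{pmatrix}.\]
We let $b_i'$ act on the factors $i,i+1$ of $W^{\otimes n}$. Further, we define operators $D_\pm$ on polynomials by
\[(D_\pm g)[u]=\frac{u\,g[q^{\pm1}u]-u^{-1}g[q^{\mp1}u]}{u-u^{-1}}.\]

\begin{lem}\label{raise}
\begin{enumerate}
\item If the $b_i$ are admissible, then so are the $b_i'$.
\item The diagonal entries of $g(b')$ at $|00\rangle,|10\rangle,|01\rangle,|11\rangle$ are $g$, $D_+g$, $D_-g$, $g$, evaluated at $b$.
\item Over $\Q(v)$, if $b$ has rank $m$, then $b'$ has rank $m+1$ and $R'=R\,r(b)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), split $W^{\otimes3}$ by the number of occupied factors. On the two three-dimensional summands, $b_1'$ and $b_2'$ are, up to order,
\[X=\begin{pmatrix}qa&\delta&0\\-\delta&q^{-1}a&0\\0&0&a\end{pmatrix},\qquad Y=\begin{pmatrix}b&0&0\\0&qb&\delta\\0&-\delta&q^{-1}b\end{pmatrix},\]
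with $a,b$ an admissible pair. Multiplying out gives
\[X^2Y-(q+q^{-1})XYX+YX^2+\delta^2Y=\bigl(a^2b-(q+q^{-1})aba+ba^2+\delta^2b\bigr)\,\mathrm{diag}(q^2,q^{-1},q^{-1}),\]
which vanishes. The other relation follows by reversing the basis and inverting $q$.

If $b=u+u^{-1}$, the $2\times2$ block of $b'$ has the eigenvalues $x_\pm=q^{\pm1}u+q^{\mp1}u^{-1}$. The projection onto the $x_+$-eigenspace is
\begin{equation}\label{proj}
\frac{b'-x_-}{x_+-x_-}=\frac1{u-u^{-1}}\begin{pmatrix}u&1\\-1&-u^{-1}\end{pmatrix}.
\end{equation}
This gives (2). For $u=v^{2k+1}$ the eigenvalues are the distinct numbers $x_{k\pm1}$, and $r(b)=v(b'-q^{-1}b)/\delta$ acts on their eigenspaces by $vu^{\pm1}$. Now (3) follows from \eqref{ratio}.
\end{proof}

The scalars $b_i^{(0)}=x_0$ are admissible of rank $0$. We put $b^{(m+1)}=(b^{(m)})'$. This gives admissible operators of rank $m$ on $S_m^{\otimes n}=\bigwedge(\C^m\otimes\C^n)$, where $S_m=W^{\otimes m}$. We call the $m$ factors of $S_m$ \emph{flavors}. The matrices $b^{(m)}$ and $(R^{(m)})^{\pm1}$ have entries in $\Z[v^{\pm1}]$. The recursion is modelled on Wenzl's formula for the operator commuting with quantum $\mathfrak{so}_{2m+1}$ \cite{We}.

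\subsection{Traces}
Put $y_j=-q^{2j-1}$ and
\[Y_m=\bigotimes_{j=1}^m\mathrm{diag}(1,y_j),\qquad d_m=\prod_{j=1}^m(1+y_j),\qquad\theta_m=\prod_{j=1}^my_j.\]
Then $Y_m\otimes Y_m$ commutes with $b^{(m)}$. Let $L_y=D_+-yD_--(1-y)$. Explicitly,
\[(L_yg)[u]=a_y(u)\bigl(g[qu]-g[u]\bigr)+a_y(u^{-1})\bigl(g[q^{-1}u]-g[u]\bigr),\qquad a_y(u)=\frac{u+yu^{-1}}{u-u^{-1}}.\]

\begin{lem}\label{trace}
Let $y=y_{m+1}$.
\begin{enumerate}
\item The partial trace of $g(b^{(m)})(1\otimes Y_m)$ over the second strand is a scalar $\mu_m(g)$, and $\mu_m\circ L_y=0$.
\item With $\Pi_y[u]=(1+q^2yu^2)(1+q^2yu^{-2})$ we have
\[\mu_{m+1}(\Pi_y\,g)=(1-q^2y)(1-q^2y^2)\,\mu_m(g).\]
\end{enumerate}
\end{lem}
\begin{proof}
For $m=0$ the functional $\mu_0$ is evaluation at $u=v$. It kills $L_{-q}g$ because $a_{-q}(v)=0$ and $g[v^{-1}]=g[v]$. Assume (1) for $m$. By Lemma \ref{raise}(2), tracing out the new flavor on the second strand turns $g(b')$ into the diagonal matrix with entries $(1+yD_-)g$ and $(D_++y)g$. These differ by $L_yg$. So the partial trace is a scalar, and $\mu_{m+1}=\mu_m\circ(1+yD_-)$.

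In $(q^2D_+D_--D_-D_+)g$ the terms $g[q^{\pm2}u]$ cancel. Evaluating at $g=1$ shows that this operator equals $q^2-1$. Consequently
\[(1+yD_-)L_{q^2y}=L_y(1+q^2yD_-),\]
which proves (1) for $m+1$.

For (2) write $\mu_m(g)=\sum_{k\ge0}w_m(k)g(x_k)$. Applying $\mu_m\circ L_y=0$ to step functions of $k$ gives
\begin{equation}\label{balance}
w_m(k)\,a_y(u)=w_m(k+1)\,a_y(q^{-1}u^{-1}),\qquad u=v^{2k+1}.
\end{equation}
This determines $w_m$ up to a scalar. The ratio $a_y(u)/a_y(q^{-1}u^{-1})$ depends on $y$ only through the factor $(1+yu^{-2})/(1+q^2yu^2)$. Replacing $y$ by $q^2y$ multiplies this factor by $\Pi_y[u]/\Pi_y[qu]$. Hence $\Pi_y(x_k)w_{m+1}(k)$ solves \eqref{balance}, and the two sides of (2) are proportional. To find the constant, apply $\mu_{m+1}\circ L_{q^2y}=0$ to $u^2+u^{-2}$. This gives
\[\mu_{m+1}(u^2+u^{-2})=-(1+q^{-2})(1+q^2y)d_m.\]
Together with $\mu_{m+1}(1)=(1+y)d_m$ it yields (2) for $g=1$.
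\end{proof}

Part (2) is a form of the classical parameter shift for the $q$-ultraspherical weight.

\subsection{The knot polynomials}
By Lemmas \ref{span} and \ref{trace}, tracing out the last strand against $Y_m$ maps the image of $\A_{n+1}$ to that of $\A_n$. For $X\in\A_n$ let $T_m(X)$ be the scalar obtained by tracing out all strands but the first. Then $T_m/d_m^{n-1}$ is a Markov trace. Write $R(\sigma)$ for the image of a braid $\sigma$.

\begin{defi}
If the knot $K$ is the closure of a braid $\sigma$ on $n$ strands, we put
\[J_m(K)=\theta_m^{\epsilon}\,T_m(R(\sigma))\in\Z[v^{\pm1}],\qquad \epsilon=\tfrac12(\mathrm{writhe}(\sigma)-n+1).\]
\end{defi}

Let $E_i$ be $d_m$ times the projection onto the $x_m$-eigenspace of $b_i$. We draw it as a cup and a cap.

\begin{prop}\label{inv}
\begin{enumerate}
\item $J_m$ is a knot invariant, and its Taylor coefficients at $v=\sqrt{-1}$ are finite type invariants.
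\item $J_m$ is the normalized Reshetikhin--Turaev invariant of the spin representation of $\mathfrak{so}_{2m+1}$. If $K$ is the closure of a word $X$ in the $R_i^{\pm1}$ and $E_i$, then $T_m(X)=\pm v^{am^2+a'm}J_m(K)$, where $a,a'\in\frac12\Z$ depend only on the word.
\end{enumerate}
\end{prop}
\begin{proof}
The $|01\rangle$ diagonal entry of $r(b)$ and the $|10\rangle$ diagonal entry of $r(b)^{-1}$ vanish. By induction the partial traces of $R$ and $R^{-1}$ are $1$ and $\theta_m$. So $J_m$ is invariant under Markov moves. The matrix $b^{(m)}/(v+v^{-1})$ has entries in $\Z[v^{\pm1}]$, and at $v=\sqrt{-1}$ its eigenvalues $(-1)^k(2k+1)$ remain distinct. Hence $R^2=1$ and $\theta_m=1$ at this point, and $\theta_mR-R^{-1}$ is divisible by $v-\sqrt{-1}$. The $k$-th Taylor coefficient therefore vanishes on singular knots with more than $k$ double points, as in \cite{BL}.

For (2) let $q_0=\sqrt{-1}/v$ be the parameter of the quantum group. The tensor square of the spin representation is $\bigoplus_{k=0}^m\bigwedge^{m-k}V$, where $V$ is the vector representation. Wenzl \cite{We} constructs an endomorphism that, after rescaling, acts on these summands by $x_k$ and whose translates are admissible. The braiding acts on them by $\pm q_0^{m/2}v^{k(k+1)}$, with a sign independent of $k$ \cite[Section 2.5]{RW}. Their quantum dimensions satisfy
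\[\frac{\dim_q\bigwedge^{m-k-1}V}{\dim_q\bigwedge^{m-k}V}=\frac{[m-k]}{[m+k+2]}\cdot\frac{q_0^{2k+3}+q_0^{-2k-3}}{q_0^{2k+1}+q_0^{-2k-1}},\]
which is \eqref{balance}. By Lemma \ref{span} the normalized quantum trace agrees with $T_m/d_m^{n-1}$ on $\A_n$. The spin representation is self-dual, with quantum dimension $q_0^{m^2}d_m$ and twist $\pm q_0^{m^2+m/2}$, and the summand $k=m$ is trivial. Collecting these scalars gives (2).
\end{proof}

In particular $J_1$ is the Jones polynomial, and $J_1(K)=\pm p$ at $v=1$.

\section{Spin polynomials at roots of unity}\label{roots}

From now on $M=2m+1\ge3$, $h=2\pi i/M$ and $\zeta=e^h$.

\subsection{The Gaussian model}
Let $\Lambda=\Z^{n-1}$ have the basis $e_i$ and the skew form $\omega$ with $\omega(e_i,e_{i+1})=1$ and $\omega(e_i,e_j)=0$ for $|i-j|>1$. Let $\T$ be the $\C[v^{\pm1}]$-algebra with basis $u^\lambda$, $\lambda\in\Lambda$, and product
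\[u^\lambda u^\nu=v^{\omega(\lambda,\nu)}u^{\lambda+\nu}.\]
Let $\T_M$ be its quotient by $v=\zeta$ and $u^{M\lambda}=1$, and let $\tr\colon\T_M\to\C$ be the trace given by the coefficient of $1$.

The elements $b_i=u^{e_i}+u^{-e_i}$ of $\T$ are admissible, because $x=u+u^{-1}$ and $x'=qu+q^{-1}u^{-1}$ satisfy $x^2-(q+q^{-1})xx'+x'^2=-\delta^2$. In $\T_M$ they have rank $m$. We write $G_i$ and $G(\sigma)$ for the images of $R_i$ and $R(\sigma)$ in $\T_M$. By \eqref{ratio},
\begin{equation}\label{weil}
G_iu^\lambda G_i^{-1}=u^{s_i\lambda},\qquad s_i\lambda=\lambda+\omega(e_i,\lambda)e_i.
\end{equation}
We write $s(\sigma)$ for the resulting action of braids on $\Lambda$. The next lemma is a version of the theorem of Rowell and Wenzl \cite{RW}.

\begin{lem}\label{gauss}
At $v=\zeta$ we have $d_m\neq0$ and $T_m=d_m^{n-1}\tr$ on $\A_n$.
\end{lem}
\begin{proof}
Clearly $d_m\ne0$, and both $T_m/d_m^{n-1}$ and $\tr$ are Markov traces. At $v=\zeta$ we have $y_{m+1}=-1$. The operator $L_{-1}$ multiplies $u^k+u^{-k}$ by $q^k+q^{-k}-2$, which is non-zero for $1\le k\le m$. So $\mu_m$ vanishes on these polynomials, and so does $\tr$. Now apply Lemma \ref{span}.
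\end{proof}

\subsection{Gauss sums}\label{sums}
Present $K$ as the closure of a braid $\sigma$ on an odd number $n$ of strands, and put $s=s(\sigma)$. Then $\Sigma(K)$ is an open book whose page $F$ is the double cover of the disc branched at $n$ points. We have $H_1(F)=\Lambda$ with intersection form $\pm\omega$, and the monodromy acts by $s$. Hence
\[H=\Lambda/(1-s)\Lambda,\qquad\lk(\lambda,\nu)=\pm\omega(\lambda,(1-s)^{-1}\nu)\bmod\Z.\]
The signs depend only on conventions and not on $K$. Define
\[Q(\lambda)=\omega(\lambda,(1-s)^{-1}\lambda)\in\tfrac1p\Z,\qquad\langle\lambda,\nu\rangle=\omega(\lambda,(1+s)(1-s)^{-1}\nu).\]
Then $\langle\cdot,\cdot\rangle$ is the polarization of $Q$, and it equals $\pm2\lk$ modulo $\Z$. Since $p$ is odd, each character of $H$ is $\chi_\nu=\exp(2\pi i\langle\cdot,\nu\rangle)$ for a unique $\nu\in H$. We put $Q^*(\chi_\nu)=Q(\nu)\bmod\Z$, so that
\begin{equation}\label{selflink}
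\ell(\chi^2)=\pm16\,Q^*(\chi).
\end{equation}

\begin{lem}\label{sum}
\begin{enumerate}
\item There is a constant $Z\ne0$, depending on $M$, such that
\[\tr(u^\lambda G(\sigma))=Z\,e^{hQ(\lambda)}\sum_\chi e^{2\pi iMQ^*(\chi)}\chi(\lambda),\]
where $\chi$ runs through the characters of $H$.
\item The sum $\Gamma_M=\sum_\chi e^{2\pi iMQ^*(\chi)}$ is non-zero.
\item If $M$ is prime to $p$, then $\tr(u^\lambda G(\sigma))=\zeta^{Q(\lambda)}\tr G(\sigma)$, with $Q(\lambda)$ read modulo $M$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\Phi(\lambda)=\tr(u^\lambda G(\sigma))$. Cyclicity and \eqref{weil} give $\tr(u^\nu u^\lambda G(\sigma))=\tr(u^\lambda u^{s\nu}G(\sigma))$. After replacing $\lambda$ by $\lambda-s\nu$ this reads
\[\Phi(\lambda+(1-s)\nu)=\zeta^{\omega(\lambda,(1+s)\nu)+\omega(\nu,s\nu)}\,\Phi(\lambda).\]
The exponent equals $Q(\lambda+(1-s)\nu)-Q(\lambda)$. This proves (3), as $1-s$ is then invertible modulo $M$. In general it shows that $e^{-hQ}\Phi$ is a function on $H$, which we write as $\sum_\kappa Z_\kappa\chi_\kappa$. The periodicity $\Phi(\lambda+M\nu)=\Phi(\lambda)$ becomes
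\[\sum_\kappa Z_\kappa\,e^{2\pi iM(\langle\nu,\kappa\rangle+Q(\nu))}\chi_{\kappa+\nu}=\sum_\kappa Z_\kappa\chi_\kappa.\]
Comparing coefficients of $\chi_\nu$ gives $Z_\nu=Z_0e^{2\pi iMQ(\nu)}$. Moreover $Z_0\ne0$ because $G(\sigma)\ne0$. This proves (1).

Finally $|\Gamma_M|^2=p\sum_{M\kappa=0}e^{2\pi iMQ(\kappa)}$. All terms equal $1$, since $2MQ(\kappa)=\langle M\kappa,\kappa\rangle$ is an integer and $p$ is odd.
\end{proof}

\subsection{Adding flavors}
Fix $\beta\ge0$. Let $X$ be a word in the $R_i^{\pm1}$ and in polynomials in the $b_i$ with coefficients in $\C[v]$. Let $\sigma_X$ be its underlying braid.

By Lemma \ref{raise}, $b^{(m+\beta)}$ is a matrix on $\beta$ new flavors whose entries are polynomials in $b^{(m)}$, and $R^{(m+\beta)}$ is $R^{(m)}$ times another such matrix. These matrices do not depend on $m$. In $X$, substitute $b_i\in\T$ for $b_i^{(m)}$ and $G_i$ for $R_i^{(m)}$, and move all $G_i$ to the right by \eqref{weil}. The result is $\widetilde XG(\sigma_X)$, where $\widetilde X$ is a matrix over $\T$ that is independent of $m$.

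\begin{defi}
For $k=1,2$ the element $\cl_k(X)\in\T$ is obtained from $\widetilde X$ as follows. Take the diagonal block in which the first $k$ strands are empty. Then trace out the other strands, using the weight $\mathrm{diag}(1,-q^{2j-2})$ on the $j$-th new flavor. We also put
\[\Pi[u]=\prod_{j=1}^\beta(1-q^{2j}u^2)(1-q^{2j}u^{-2}),\qquad C_\beta=\prod_{j=1}^\beta(1+q^{2j})(1-q^{4j-2}).\]
\end{defi}

\begin{lem}\label{close}
At $v=\zeta$ we have
\begin{align}
T_{m+\beta}(X)&=d_m^{n-1}\tr\bigl(\cl_1(X)G(\sigma_X)\bigr),\label{one}\\
T_{m+\beta}(\Pi(b_1)X)&=C_\beta\,d_m^{n-1}\tr\bigl(\cl_2(X)G(\sigma_X)\bigr).\label{two}
\end{align}
\end{lem}
\begin{proof}
At $v=\zeta$ we have $y_{m+j}=-q^{2j-2}$. Since $T_{m+\beta}(X)$ is a scalar operator on the first strand, we may evaluate it with the new flavors empty there. Lemma \ref{gauss} then gives \eqref{one}.

For \eqref{two} we first work over $\Q(v)$. Tracing out the strands $3,\dots,n$ turns $X$ into $g(b^{(m+\beta)})$ for some polynomial $g$. Applying Lemma \ref{trace}(2) $\beta$ times gives
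\[T_{m+\beta}\Bigl(\prod_{j=1}^\beta\Pi_{y_{m+j}}(b_1)X\Bigr)=\prod_{j=1}^\beta(1-q^2y_{m+j})(1-q^2y_{m+j}^2)\cdot\mu_m(g).\]
The block of $g(b^{(m+\beta)})$ in which the new flavors are empty is $g(b^{(m)})$. So $\mu_m(g)$ is obtained from $X$ by leaving the new flavors empty on two strands, tracing them out on the others, and applying $T_m$. In this form both sides are Laurent polynomials in $v$. Specialize to $v=\zeta$ and use Lemma \ref{gauss}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propTheta}]
Write $\cl_1(R(\sigma))=\sum_\lambda p_\lambda(v)u^\lambda$ with $p_\lambda\in\Z[v^{\pm1}]$. At $v=\zeta$ we have $\theta_{m+\beta}/\theta_m=(-1)^\beta q^{\beta(\beta-1)}$. By \eqref{one} and Lemma \ref{sum}, we have $J_m(K)(\zeta)\neq0$ for every odd $M$, and
\begin{equation}\label{theta}
\Theta_\beta(K)=\bigl((-1)^\beta q^{\beta(\beta-1)}\bigr)^\epsilon\sum_\lambda p_\lambda(v)\,v^{Q(\lambda)}
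\end{equation}
has the required property. It is unique because its values are prescribed at infinitely many points.
\end{proof}

\begin{exa}
For $\sigma=(\sigma_1\sigma_2^{-1})^2$ and $\beta=1$ one finds
\[\cl_1(R(\sigma))=1-v\,b_{(1,1)}-v^{-2}\,b_{(1,1)}b_{(3,2)},\qquad Q(x,y)=\tfrac35(y^2+xy-x^2),\]
where $b_\lambda=u^\lambda+u^{-\lambda}$. Since $\epsilon=-1$, this gives $\Theta_1=1+2v^{8/5}+2v^{-8/5}$.
\end{exa}

\section{The torsion of the double branched cover}\label{tors}

\subsection{The main theorem}
We keep the notation of section \ref{sums}. The expression $\Theta_\beta(e^h)$ is evaluated with $v^{1/p}=e^{h/p}$.

\begin{thm}\label{main}
There are real numbers $t(\chi)$, indexed by the non-trivial characters of $H$, with $|t(\chi)|=|\tau(\chi^2)|$ and the following property. For each fixed $\beta\ge1$, as $M=2m+1\to\infty$,
\[\Gamma_M\,\frac{J_{m+\beta}(K)(\zeta)}{J_m(K)(\zeta)}=\Theta_\beta(e^h)+(2\beta-1)!!\,(-8h)^\beta\sum_{\chi\ne1}e^{2\pi iMQ^*(\chi)}t(\chi)^\beta+O(|h|^{\beta+1}).\]
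\end{thm}

The proof uses three lemmata. For a character $\chi$ of $\Lambda$, let $\ev_\chi\colon\T\to\C$ be the homomorphism with $v\mapsto1$ and $u^\lambda\mapsto\chi(\lambda)$, and let $\mathfrak m_\chi$ be its kernel. Define
\[I_\chi\Bigl(\sum p_\lambda(v)u^\lambda\Bigr)=\sum p_\lambda(e^h)e^{hQ(\lambda)}\chi(\lambda).\]
This is an entire function of $h$, whose value at $h=0$ is given by $\ev_\chi$. Lemma \ref{sum}(1) says that
\begin{equation}\label{sectors}
\tr(P\,G(\sigma))=Z\sum_\chi e^{2\pi iMQ^*(\chi)}I_\chi(P)\qquad\text{for }P\in\T.
\end{equation}

\begin{lem}\label{order}
If $P\in\mathfrak m_\chi^{2N}$, then $I_\chi(P)=O(|h|^N)$.
\end{lem}
\begin{proof}
The ideal $\mathfrak m_\chi^{2N}$ is spanned over $\C[v^{\pm1}]$ by elements $(v-1)^{2N-k}\prod_{j=1}^k(u^{\lambda_j}-\chi(\lambda_j))$. Applying $I_\chi$ to the product gives a constant times
\[\sum_{\eta\in\{0,1\}^k}(-1)^{|\eta|}e^{h\varphi(\eta)},\]
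where $\varphi$ is a polynomial of degree at most two. The alternating sum kills polynomials in $\eta$ of degree less than $k$. So it is $O(|h|^{k/2})$.
\end{proof}

Write $\sigma=\sigma_{i_1}^{\pm1}\cdots\sigma_{i_c}^{\pm1}$, and let $\lambda_t$ be the image of $e_{i_t}$ under the product of the first $t-1$ letters. For a unitary character $\chi$ of $\Lambda$, let $B(\sigma,\chi)$ be the ordered product of the real $n\times n$ matrices that differ from the identity by the block
\[\begin{pmatrix}\chi(\lambda_t)+\chi(\lambda_t)^{-1}&1\\-1&0\end{pmatrix}^{\pm1}\]
in rows and columns $i_t,i_t+1$. Let $B_{>k}$ be its principal submatrix on the indices greater than $k$.

\begin{lem}\label{classical}
We have $\ev_\chi\cl_k(R(\sigma))=\det(1-B_{>k})^\beta$. Moreover $\Theta_1(1)=\pm p$.
\end{lem}
\begin{proof}
At $v=1$ the matrix $b'$ equals $b$ times the identity, so the new flavors are independent. On each of them $r(b_i)$ acts on $W^{\otimes n}=\bigwedge\C^n$ as the exterior power of the above matrix, which has determinant $1$. All weights become $\mathrm{diag}(1,-1)$. So each flavor contributes the alternating sum of the principal minors of $B_{>k}$. For $\beta=1$ and $\chi=1$ this is also the computation of $J_1(K)$ at $v=1$.
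\end{proof}

\begin{lem}\label{torsion}
If $\chi$ is a character of $H$ with $\chi(e_1)\ne1$, then
\[|\tau(\chi^2)|=\frac{|\det(1-B_{>2})|}{|1-\chi(e_1)^2|^2}.\]
\end{lem}
\begin{proof}
Join a base point on the boundary of the disc to the $n$ branch points by standard arcs. They lift to edges $g_1,\dots,g_n$ in $F$, running between the two lifts of the base point. The page collapses onto this graph, and $e_i$ is the class of $g_ig_{i+1}^{-1}$. The two halves of $\partial F$ collapse to the words
\[w_+=g_1g_2^{-1}g_3\cdots g_n,\qquad w_-=g_1^{-1}g_2g_3^{-1}\cdots g_n^{-1}.\]
The generator $\sigma_i$ acts by $g_i\mapsto g_ig_{i+1}^{-1}g_i$ and $g_{i+1}\mapsto g_i$, compare \cite{Wa}. Let $\phi$ be the automorphism given by $\sigma$.

The open book is thus simple homotopy equivalent to a complex with two vertices, the edges $g_i$, two-cells $\rho_i$ attached along $\phi(g_i)g_i^{-1}$, and two three-cells. The boundaries of the three-cells are $\sum_i(\partial w_\pm/\partial g_i)\rho_i$, in terms of Fox derivatives.

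Choose unit complex numbers $z_i$ with $z_i/z_{i+1}=\chi(e_i)$. The homomorphism $g_i\mapsto z_i$ is $\phi$-invariant, because $\chi$ is $s$-invariant and $\phi$ fixes $w_+$, which has exponent sum $1$. The local system $\chi^2$ is given by $g_i\mapsto z_i^2$.

With $u=z_i/z_{i+1}$, the Fox matrix of $\sigma_i$ has the block $\left(\begin{smallmatrix}1+u^2&-u^2\\1&0\end{smallmatrix}\right)$. Divide each row by the $z$-value of the corresponding word, and multiply the $j$-th column by $z_j$. The block becomes $\left(\begin{smallmatrix}u+u^{-1}&-1\\1&0\end{smallmatrix}\right)$. By the chain rule, the Fox matrix of $\phi$ is conjugate to the transpose of $B(\sigma,\chi)$ by a diagonal matrix. So the minor of $\partial_2$ on the indices $3,\dots,n$ is $\pm\det(1-B_{>2})$.

The $2\times2$ minor of $\partial_1$ on $g_1,g_2$ is $\pm(z_1^2-z_2^2)$. The $2\times2$ minor of $\partial_3$ on $\rho_1,\rho_2$ is $\pm(z_1^{-2}-z_2^{-2})$. Both have absolute value $|1-\chi(e_1)^2|$, which is non-zero because $\chi$ has odd order. The complex is therefore acyclic if and only if the first minor is non-zero, and its torsion is the first minor divided by the other two \cite[Section 2]{Tu}.
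\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use a polynomial partition of unity to apply \eqref{two} near each non-trivial character and \eqref{one} near the trivial one.

The numbers $b_i(\chi)=\chi(e_i)+\chi(e_i)^{-1}$ form a finite set that does not contain $-2$. At $v=1$ we have $\Pi(b)=(4-b^2)^\beta$. Put $N=\beta+1$. By the Chinese remainder theorem there is $\rho\in\C[v,b]$ with
\[\rho\in(v-1,b-2)^{2N},\qquad \pi:=1-\Pi\rho\in(v-1,b-x)^{2N}\]
for all $x\ne2$ in this set. Write $\pi_j=\pi(b_j)$, and insert the identity
\[1=\pi_{n-1}\cdots\pi_1+\sum_{i=1}^{n-1}\Pi(b_i)\rho(b_i)\pi_{i-1}\cdots\pi_1\]
into $T_{m+\beta}(R(\sigma))$.

We evaluate the first term by \eqref{one} and \eqref{sectors}. The matrix that represents $b_i-b_i(\chi)$ on the new flavors has entries in $\mathfrak m_\chi$. If $\chi\ne1$, then some $b_i(\chi)\ne2$, so $\pi_{n-1}\cdots\pi_1$ has entries in $\mathfrak m_\chi^{2N}$. If $\chi=1$, then $\pi_{n-1}\cdots\pi_1-1$ has entries in $\mathfrak m_\chi^{2N}$. By Lemma \ref{order} the first term is
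\[Zd_m^{n-1}\bigl(I_1(\cl_1R(\sigma))+O(|h|^{\beta+1})\bigr).\]

For the $i$-th term of the sum, let $\gamma=(\sigma_2\sigma_1)(\sigma_3\sigma_2)\cdots(\sigma_i\sigma_{i-1})$. By Lemma \ref{braid}, $R(\gamma)$ conjugates $b_i$ to $b_1$, and $s(\gamma)e_i=e_1$. By cyclicity the term equals $T_{m+\beta}(\Pi(b_1)X)$ with
\[X=R(\gamma)\,\rho(b_i)\pi_{i-1}\cdots\pi_1\,R(\sigma)R(\gamma)^{-1}.\]
By \eqref{two} this is $C_\beta d_m^{n-1}\tr(P\,G(\sigma))$, where $P\in\T$ is obtained from $\cl_2(X)$ by applying $s(\gamma)^{-1}$ to exponents. Put $\widetilde\chi=\chi\circ s(\gamma)^{-1}$. As in Lemma \ref{classical},
\[\ev_\chi(P)=\rho(b_i(\chi))\prod_{j<i}\pi(b_j(\chi))\cdot\det\bigl(1-B(\gamma\sigma\gamma^{-1},\widetilde\chi)_{>2}\bigr)^\beta,\]
with $\rho$ and $\pi$ taken at $v=1$. This vanishes unless $i$ is the least index with $\chi(e_i)\ne1$. In that case it equals $((-1)^\epsilon t(\chi))^\beta$, where we define
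\[t(\chi)=(-1)^\epsilon\,\frac{\det\bigl(1-B(\gamma\sigma\gamma^{-1},\widetilde\chi)_{>2}\bigr)}{4-b_i(\chi)^2}.\]
This number does not depend on $\beta$. The braid $\gamma\sigma\gamma^{-1}$ defines the same open book, with $\chi$ corresponding to $\widetilde\chi$. So Lemma \ref{torsion} gives $|t(\chi)|=|\tau(\chi^2)|$.

We have $C_\beta=(2\beta-1)!!(-8h)^\beta+O(|h|^{\beta+1})$. Now add up all terms, divide by $T_m(R(\sigma))=Zd_m^{n-1}\Gamma_M$, and multiply by $(\theta_{m+\beta}/\theta_m)^\epsilon$. By \eqref{theta} this gives the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The spin polynomials determine $p$ through $J_1$, and all $\Theta_\beta$ through Proposition \ref{propTheta}. The sums
\[S_\beta(M)=\sum_{\chi\ne1}e^{2\pi iMQ^*(\chi)}t(\chi)^\beta\qquad(\beta\ge0)\]
depend only on $M$ modulo $p$, and every residue class contains arbitrarily large odd $M$. Let $M\to\infty$ within one class. For $\beta=1$ the right hand side of Theorem \ref{main} tends to $\Theta_1(1)\ne0$. This determines $\Gamma_M=1+S_0(M)$. The theorem then determines $S_\beta(M)$ for every $\beta\ge1$.

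Fourier inversion in $M$ gives all power sums of the numbers $t(\chi)$ on each level set of $Q^*$. Hence it gives the multiset of pairs $(Q^*(\chi),t(\chi))$. Since squaring permutes the characters, the claim follows from \eqref{selflink}.
\end{proof}

\subsection{Rational knots}
Franz's lemma is not directly available here, because Theorem \ref{thmB} does not provide a group isomorphism. A single faithful character turns out to be enough.

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $K$ and $K'$ be rational knots with the same spin polynomials. Their covers are lens spaces with the same order $p$, and we may assume $p>1$. Orient the two core circles $g,g'$ of $\Sigma(K)$ so that $\lk(g,g')=1/p$. Let $\psi$ be a faithful character, with $\psi(g)=e^{2\pi ia/p}$ and $\psi(g')=e^{2\pi ib/p}$. Then $\ell(\psi)=ab/p$. The oriented lens space is determined by the unordered pair $\{b/a,a/b\}$ of residues modulo $p$, and it determines the rational knot \cite{Sch}.

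By Theorem \ref{thmB} there is a character $\psi'$ for $K'$ with the same self-linking and torsion. Define $a',b'$ for it in the same way. Then $a'b'\equiv ab$, so $a'$ and $b'$ are units modulo $p$.

Let $\xi=-e^{\pi i/p}$, a primitive $p$-th root of unity, and put $C(x)=\xi^x+\xi^{-x}$. Then $|\tau(\psi)|^{-1}=|C(a+b)-C(a-b)|$. So for $a''=a'$ or $a''=-a'$ we have
\[C(a+b)+C(a''-b')=C(a''+b')+C(a-b).\]
Apply the Galois automorphism $\xi\mapsto\xi^2$ and use $C(2x)=C(x)^2-2$. It follows that the two sides also have the same sum of squares, so they agree term by term in some order. Since $C(a+b)\neq C(a-b)$, we get
\[a''+b'\equiv\pm(a+b),\qquad a''-b'\equiv\pm(a-b).\]
Thus $(a',b')$ equals $(a,b)$ up to order and signs. The congruence $a'b'\equiv ab$ forces the two signs to agree. Hence $b'/a'\equiv(b/a)^{\pm1}$, and $K$ is isotopic to $K'$. The statement about finite type invariants follows from Proposition \ref{inv}(1).
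\end{proof}

\section{Alternating knots}\label{alt}

\subsection{The correction terms}
Take a reduced alternating diagram of $K$ with $c$ crossings. Shade its regions so that every crossing looks like a positive braid generator when its shaded corners point left and right. The Tait graph has the shaded regions as vertices and the crossings as edges. Let $\cC,\cF\subset\Z^c$ be its lattices of cuts and flows, and let $\pi_\cC,\pi_\cF$ be the orthogonal projections onto their spans. The group
\[\Z^c/(\cC\oplus\cF)\cong\cF^*/\cF\cong\cC^*/\cC\]
has order $p$.

For a class of characteristic covectors of $\cF$ modulo $2\cF$, let $d_\cF$ be the minimum of $(|\kappa|^2-\operatorname{rank}\cF)/4$ over the class. Ozsv\'ath and Szab\'o \cite{OS} identify these classes with $\mathrm{Spin}^c(\Sigma(K))$ in such a way that $d=-d_\cF$, see also \cite[Section 1.1]{Gr}. Since $p$ is odd, the classes are in bijection with the elements $x\in\cF^*/\cF$.

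If $\kappa\in\{\pm1\}^c$, then $\pi_\cF\kappa$ is characteristic. It is minimal in its class, because $|\kappa+2\varphi|^2\ge|\kappa|^2$ for all $\varphi\in\cF$. Therefore
\begin{equation}\label{short}
|\pi_\cF\kappa|^2=4d_\cF([\kappa])+\operatorname{rank}\cF.
\end{equation}
The same holds for $\cC$.

\begin{proof}[Proof of Theorem \ref{thmC}]
\emph{Step 1: a state sum.} Put the point at infinity in a shaded region. Move all crossings onto one horizontal line, with their shaded corners pointing left and right. The diagram is then the closure of a word $X$, which consists of a row of crossings $R_i$ with $i$ odd, followed by letters $E_j$.

Let $M$ be prime to $p$. By Proposition \ref{inv}(2), at $v=\zeta$ we have
\[T_{m+1}(X)/T_m(X)=\pm\zeta^{a'}\Theta_1(\zeta),\]
with $a'$ independent of $M$. We expand the numerator in the last flavor. By \eqref{proj}, $E^{(m+1)}$ vanishes on $|00\rangle$ and $|11\rangle$. On the other two states it is $E^{(m)}$ times $\left(\begin{smallmatrix}-u^2&-u\\u&1\end{smallmatrix}\right)$ with $u=v^{2m+1}$. At $v=\zeta$ this matrix is $\left(\begin{smallmatrix}-1&-1\\1&1\end{smallmatrix}\right)$, and the weight of the flavor is $\mathrm{diag}(1,-1)$. So cups, caps and the closure contribute only signs. The crossings come in three types:
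\begin{enumerate}
\item $00\to00$ or $11\to11$, with weight $1$;
\item $10\to01$ or $01\to10$, with weight $\pm v$;
\item $10\to10$, with weight $vb=vu+vu^{-1}$.
\end{enumerate}
A \emph{state} consists of a non-vanishing assignment of $0$ and $1$ to the segments of the diagram, with $0$ on the open strand, and a choice of summand $vu^{\xi_e}$ at each crossing $e$ of type (3). Put $\xi_e=0$ at the other crossings. By Lemma \ref{gauss},
\[T_{m+1}(X)=d_m^{n-1}\sum_{\text{states}}\pm\,\zeta^{k}\tr(X_\xi).\]
Here $k$ counts the crossings of types (2) and (3), and $X_\xi\in\T_M$ is the image of $X$ with $u^{\xi_ee_i}$ inserted at each crossing $e$ in position $i$.

To compute $\tr(X_\xi)$ we use the spin model representation of $\T_M$ \cite{Jo}. Its basis consists of sequences $z_0,z_2,\dots\in\Z/M$, with one entry for each shaded gap between the strands. For odd $i$ the element $u^{e_i}$ multiplies by $\zeta^{z_{i-1}-z_{i+1}}$, and for even $i$ it lowers $z_i$ by $2$. The trace of this representation is a multiple of $\tr$. Up to a scalar, $E_i$ imposes $z_{i-1}=z_{i+1}$ for odd $i$, and it is the all-ones matrix in $z_i$ for even $i$. Also $f[\zeta^l]=\zeta^{(l^2-1)/4}$. Hence
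\[\tr(X_\xi)=\mathrm{const}\cdot\sum_{l\in\cC/M\cC}\zeta^{|l|^2/4+\xi\cdot l}=\zeta^{-|\pi_\cC\xi|^2}\tr(X_0),\]
by completing the square modulo $M$. As this holds for infinitely many $M$, we obtain
\begin{equation}\label{states}
\Theta_1(K)\doteq\sum_{\text{states}}\pm\,v^{\,k-|\pi_\cC\xi|^2}.
\end{equation}

\emph{Step 2: the exponents.} Read $1$ as an upward arrow and $0$ as a downward arrow. The arrows of a state form a cycle in the plane, so they define a height function on the regions.

At each crossing take half the height difference between the two shaded corners. This gives a vector $\gamma\in\cC$, which is $\pm1$ at the crossings of type (1) and $0$ elsewhere. In the same way the unshaded corners give a vector $\varphi\in\cF$, which is $\pm1$ at the crossings of type (2) and $0$ elsewhere. Thus $\kappa=\gamma+\varphi+\xi$ lies in $\{\pm1\}^c$ and has the same class as $\xi$. Since $k=|\varphi|^2+|\xi|^2$ and $\varphi\cdot\xi=0$,
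\[k-|\pi_\cC\xi|^2=|\varphi|^2+|\pi_\cF\xi|^2=|\pi_\cF\kappa|^2.\]
By \eqref{short} and \eqref{states} we get $\Theta_1(K)\doteq\sum_xN_x\,v^{4d_\cF(x)}$, where $N_x$ is the signed number of states with $[\xi]=x$.

\emph{Step 3: the coefficients.} Let $\chi$ be a character of $\Z^c/(\cC\oplus\cF)$. Then $\sum_xN_x\chi(x)$ is the state sum at $v=1$, with $b=\chi(e)+\chi(e)^{-1}$ at the crossing $e$. For $\chi=1$ it equals $T_1(X)$ at $v=1$, which is $\pm p$. We show that it vanishes for $\chi\ne1$. This implies that all $N_x$ equal the same sign, and it finishes the proof.

As $\chi$ is trivial on flows and on cuts, we can label the regions by unit complex numbers such that $\chi(e)$ is both the ratio of the shaded labels and the ratio of the unshaded labels at $e$. Label each segment by the product of the two adjacent labels. If the inputs of a crossing are labelled $z_1,z_2$, then $\chi(e)=z_1/z_2$ and the outputs are labelled $z_1^2/z_2,z_1$.

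At each horizontal level consider the two vectors $\eta_\pm=((-1)^iz_i^{\pm1})_i\in\C^n$. Every letter of $X$ intertwines exterior multiplication by these vectors on $W^{\otimes n}=\bigwedge\C^n$. For a crossing this holds because $\left(\begin{smallmatrix}b&1\\-1&0\end{smallmatrix}\right)$ maps the input vector to the output vector. For $E_j$ it holds because $z_j=z_{j+1}$ on both sides, and $(1,-1)$ spans both the kernel and the image of $\left(\begin{smallmatrix}-1&-1\\1&1\end{smallmatrix}\right)$.

If $\chi\neq1$, then $\chi(e)\ne\pm1$ for some $e$. So $\eta_+$ and $\eta_-$ are independent at the closure level, which is adjacent to the row of crossings. Choose a non-zero combination $\eta$ with first coordinate $0$. The block of $X$ with the first strand empty commutes with $\eta\wedge$, which is an acyclic differential on $\bigwedge\C^{n-1}$. The state sum is the supertrace of this block, and so it is zero.
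\end{proof}

\subsection{Mutation}

\begin{proof}[Proof of Corollary \ref{corMut}]
Let $\cF,\cC$ and $\cF',\cC'$ be the lattices of the two knots. Since $d_\cF(x)=d_\cF(-x)$, the exponent belonging to $x=0$ is the only one with an odd coefficient in $\Theta_1$. So by Theorem \ref{thmC} both knots have the same multiset of numbers $4d_\cF(x)-4d_\cF(0)$.

Modulo $\Z$ this number is the norm of $x$ in the discriminant form. As $p$ is prime, the norm determines $x$ up to sign. Hence there is an isometry $\cF^*/\cF\cong\cF'^*/\cF'$ under which $d_\cF-d_{\cF'}$ is a constant $k$.

Following \cite[Section 2]{Gr}, use this isometry to glue $\cF$ and $\cC'$ to a positive definite unimodular lattice. By Step 3 above, every class contains a vector with entries $\pm1$. So \eqref{short} gives $d_{\cC'}=-d_{\cF'}$, and the shortest characteristic vector of the glued lattice has norm equal to its rank plus $4k$. By Elkies' theorem \cite{El} this norm is at most the rank, so $k\le0$. By symmetry $k=0$.

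Thus the two covers have isomorphic correction terms, as functions on the torsors of $\mathrm{Spin}^c$ structures. By \cite[Theorem 1.1]{Gr}, alternating knots with this property are mutants.
\end{proof}

\subsection{Comparison with colored $\mathfrak{sl}_N$ homology}
The $\beta$ new flavors play a role similar to that of the tuples in \cite{Wed}. At $v=1$ they are independent copies of a single flavor, and this is why the $\beta$-th power of the torsion appears in Theorem \ref{main}.

There is also a direct connection. Bodish, Elias and Rose \cite{BER} equip the $\bigwedge^m$-colored $\mathfrak{sl}_{2m}$ homology with an involution. They show that the resulting theory categorifies the spin polynomial for $m\le3$, and for all $m$ subject to technical conjectures. If these hold, Theorem \ref{thmA} implies that the exterior-colored homologies, together with their involutions, classify rational knots.

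We have not shown that the exterior-colored HOMFLY polynomials alone classify rational knots. Our method also does not extend Corollary \ref{corMut} to all alternating knots. Theorems \ref{thmB} and \ref{thmC} give multisets, whereas Greene's theorem needs the correction terms as a function on a torsor. In general Conjecture \ref{conjV} remains open.

\end{document}
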